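\documentclass[amsmath,amssymb,aps,jmp]{revtex4}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Ex}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\veps}{\varepsilon}
\newcommand{\fii}{\varphi}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ket}[1]{|{#1}\rangle}
\newcommand{\bra}[1]{\langle{#1}|}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\val}{\mathrm{val}}

\begin{document}

\title{A universal linear form for quantum streaming algorithms with deletions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
\noindent
We show that any one-pass quantum algorithm that tolerates deletions on streams of polynomial length can be replaced by a quantum linear sketch on twice as many qubits, and that such sketches keep the exponential quantum advantage for Max-DiCut.
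\end{abstract}

\maketitle

\section{Introduction}

In 2014 Li, Nguyen and Woodruff \cite{LNW14} explained a regularity in the theory of data streams. When a vector $x\in\Z^d$ is presented as a sequence of insertions and deletions (the \emph{turnstile model}), the known small-memory algorithms store a linear image
\begin{equation}\label{classical}
x\mapsto Ax
\end{equation}
of the input. They proved that this form is essentially forced on any algorithm that works for sufficiently long streams. Later work treats nonnegative streams \cite{AHLW16}, modular updates \cite{HLY19} and streams of polynomial length \cite{JLY26}, and finds limits to the equivalence \cite{KP20}. All of it concerns classical memory. For quantum memory one may ask (a) whether algorithms that tolerate deletions have a comparable normal form, and (b) whether the known quantum advantages survive deletions.

To our knowledge both questions have been open. The classical arguments for (a) study the transition graph of the memory states or condition on their values, and neither is possible for qubits. As for (b), the quantum algorithms for triangle counting \cite{Kal21}, Max-DiCut \cite{KPV24} and Max-$k$SAT \cite{WY26} are designed for streams without deletions (see also \cite{KPV25,Vor26}). They measure their memory as items arrive, and a later deletion cannot undo this. We answer (a) affirmatively in Theorem~\ref{thm}, for streams of polynomial length and at the cost of a factor $2$ in memory. We answer (b) affirmatively for Max-DiCut in Proposition~\ref{prop:dicut}.

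The proof of Theorem~\ref{thm} follows the strategy used by Busch and Pearson \cite{BP07}, after Werner \cite{Wer04}, for joint measurements of position and momentum. A device that is accurate for all inputs is averaged over the translation group. The result is a covariant device of the same accuracy, provided that no weight is lost in the averaging. In \cite{BP07} finite error bars stop weight from escaping to infinity. In our problem the weight could spread over too many characters of the group, and we show that bounded memory prevents this.

\section{Quantum streaming and linear sketches}

\subsection{Preliminaries}

All Hilbert spaces are finite dimensional. A channel $\Lambda$ is a completely positive trace-preserving map, and $\Lambda^*$ is its adjoint. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm and $e(t)=e^{2\pi it}$. Complex powers and logarithms of a positive operator are taken on its support.

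The relative entropy is $H(\rho\|\sigma)=\tr\,\rho(\ln\rho-\ln\sigma)$. For a finite family of states $\rho(u)$ with uniform average $\bar\rho=\Ex_u\rho(u)$, the \emph{Holevo information} is
\begin{equation}
\chi(\rho)=\Ex_u H(\rho(u)\|\bar\rho).
\end{equation}
It lies between $0$ and the logarithm of the dimension.

Distances between probability distributions are total variation distances. If the same measurement is applied to unit vectors $\fii$ and $\psi$, the distance between the outcome distributions is at most
\begin{equation}\label{pure}
\big(1-|\langle\fii|\psi\rangle|^2\big)^{1/2}\le\|\fii-\psi\|.
\end{equation}

\subsection{Streams with deletions}

A \emph{stream} is a finite sequence of insertions $(i,+)$ and deletions $(i,-)$, with $1\le i\le d$. Its \emph{net vector} $x\in\Z^d$ counts the insertions minus the deletions of each $i$. We call a stream \emph{ordered} if all insertions precede all deletions. If $x\ge0$, no coordinate becomes negative along an ordered stream.

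An \emph{$S$-qubit algorithm} $\A$ has memory $\C^D$, $D=2^S$. It consists of an initial state $\rho_{\rm in}$, a channel for each of the $2d$ updates, and a final measurement $(E_o)$ with finitely many outcomes. The channels are arbitrary, so intermediate measurements, resets and fresh random bits are allowed. Classical registers count as memory. An algorithm whose channels depend on time fits this description once a counter is added.

A \emph{problem} assigns a set of admissible outputs to each $x$ in some subset of $\Z^d$. This covers promise problems, approximation and search.

\subsection{Quantum linear sketches}

A \emph{quantum linear sketch} on $s$ qubits consists of a unit vector $\fii\in\C^{2^s}$, commuting unitaries $U_1,\dots,U_d$, and a final measurement. The update $(i,\pm)$ applies $U_i^{\pm1}$. Thus the memory transforms under a unitary representation $U(x)=\prod_iU_i^{x_i}$ of the translation group $\Z^d$. In a common eigenbasis the final state is
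\begin{equation}\label{sketch}
U(x)\fii=\sum_j\fii_j\,e(\theta_j\cdot x)\,\ket j,\qquad\theta_j\in\R^d.
\end{equation}
Such states are familiar from quantum automata and fingerprinting \cite{AF98,BCWW01}. A classical sketch (\ref{classical}), taken modulo an integer, is the case in which $U(x)$ shifts a register by $Ax$.

A tensor product of sketches is a sketch. So is a random choice among sketches, since one can store the seed in superposition, let it control the unitaries, and measure it at the end.

Sketches can be merged across sites, by a standard use of entanglement (compare \cite{GKRW06}).

\begin{proposition}\label{prop:merge}
Let a sketch on $s$ qubits be given, and let $k$ parties hold $x^{(1)},\dots,x^{(k)}\in\Z^d$. If they share entanglement with a referee, the referee can obtain $U(x^{(1)}+\dots+x^{(k)})\fii$ from one simultaneous message of $s$ classical bits per party.
\end{proposition}

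\begin{proof}
Label the eigenbasis by $j\in\{0,1\}^s$ and share $\sum_j\fii_j\ket j^{\otimes(k+1)}$. Party $l$ applies $U(x^{(l)})$, measures each qubit in the Hadamard basis, and sends the outcome $w_l$. The referee then holds the required vector up to the known signs $(-1)^{j\cdot(w_1+\dots+w_k)}$, and removes them.
\end{proof}

\section{Quantum advantage for linear sketches}

\subsection{Oblivious cuts}

In this section the coordinates of $x$ are the ordered pairs $p=(u,v)$ of distinct vertices out of $n$, and $x_p$ is the final multiplicity of a directed edge. We assume $0\le x_p\le\mu$, and $m=\sum_px_p>0$. Nothing is assumed about intermediate multiplicities. The Max-DiCut value $\opt$ is the largest number of edges leaving a set of vertices. A uniformly random set shows that $\opt\ge m/4$.

Let $z(v)=(z_1(v),z_2(v))$ be the out-degree and in-degree of $v$. If $v$ is not isolated, its \emph{bias} is $b(v)=(z_1-z_2)/(z_1+z_2)$. An \emph{oblivious rule} is a measurable map $f:[-1,1]\to[0,1]$. Selecting each vertex independently with probability $f(b(v))$ gives a cut of expected value
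\begin{equation}
\val_f=\sum_{(u,v)}x_{(u,v)}\,f(b(u))\,\big(1-f(b(v))\big)\le\opt.
\end{equation}
The rule has \emph{ratio} $\alpha$ if $\val_f\ge\alpha\,\opt$ for every directed graph with nonnegative real weights. There are rules of ratio $0.483$ \cite{FJ15} and $0.4844$ \cite{Sin23}.

We need a rule that is \emph{smooth}, that is, the restriction of a $C^\infty$ function on $\R$. Smoothing was used for a similar purpose in \cite{SSSV23}.

\begin{proposition}\label{prop:smooth}
If there is a rule of ratio $\alpha$, then for each $\gamma\in(0,\frac12)$ there is a smooth rule of ratio $\alpha-16\gamma$.
\end{proposition}

\begin{proof}
Let $f$ have ratio $\alpha$, and let $\zeta$ have a smooth density supported in $[-1,1]$. Then $f_\gamma(b)=\Ex f((1-\gamma)b+\gamma\zeta)$ is smooth.

Given a graph, draw independent copies $\zeta_v$ and add one new vertex. Join each $v$ to it by edges of total weight $\frac\gamma{1-\gamma}\deg v$, a fraction $(1+\zeta_v)/2$ of which leaves $v$. The bias of $v$ becomes $(1-\gamma)b(v)+\gamma\zeta_v$. The added weight is at most $4\gamma m$, and the optimum does not decrease. Applying $f$ to the new graph and averaging over the $\zeta_v$ gives $\val_{f_\gamma}+4\gamma m\ge\alpha\,\opt$. Finally, $m\le4\,\opt$.
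\end{proof}

\subsection{Sketches for edge averages}

The quantum algorithm of \cite{KPV24} lets the two ends of an edge interfere at the moment the edge arrives, as in the hidden matching protocol \cite{BJK04}. We postpone the interference to the end of the stream. For this, each branch of a superposition records in a linear register which edge it holds, and carries the degrees in its phase.

\begin{proposition}\label{prop:edge}
Fix smooth $f,g:[-1,1]\to[0,1]$ and $\veps>0$. There is a quantum linear sketch on $(\mu\log n)^{O(1)}$ qubits which, with probability at least $2/3$, outputs $m$ and an estimate of
\[
I=\sum_{(u,v)}x_{(u,v)}\,f(b(u))\,g(b(v))
\]
with error at most $\veps m$.
\end{proposition}

\begin{proof}
Put $q=20\mu n^6$ and keep $m$ in a counter modulo $q$. We run one copy of the following construction for every power of two $\hat m\le2\mu n^2$, and in the end use the copy with $m\le\hat m<2m$.

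\emph{Degree classes.} Choose a smooth $w:\R\to[0,1]$ supported in $[\frac12,2]$ with $\sum_{k\in\Z}w(2^{-k}t)=1$ for $t>0$. Let $F$ be a smooth function on $\R^2$, supported in $[-1,3]^2$, which on the quadrant $z\ge0$ equals
\[
w(z_1+z_2)\,f\big((z_1-z_2)/(z_1+z_2)\big).
\]
Define $F'$ likewise from $g$, and put $F_k(z)=F(2^{-k}z)$, $F'_l(z)=F'(2^{-l}z)$. Then
\[
I=\sum_{1\le2^k,2^l\le\hat m}I_{kl},\qquad I_{kl}=\sum_{(u,v)}x_{(u,v)}F_k(z(u))F'_l(z(v)).
\]
There are $\kappa^2$ terms, with $\kappa=1+\log_2\hat m$. It is enough to estimate each within $\veps'm$, where $\veps'=\veps/\kappa^2$, with failure probability at most $1/(3\kappa^2)$.

Fix $k,l$. Periodizing $F_k$ with period $q$ does not change it on $[0,m]^2$. The absolute sum of the resulting Fourier coefficients is a Riemann sum, of mesh $2^k/q\le1$, for the modulus of the rapidly decreasing Fourier transform of $F$. Hence, for integer $z\in[0,m]^2$,
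\begin{equation}\label{fourier}
F_k(z)=\sum_{\lambda\in\Z_q^2}c_\lambda\,e(\lambda\cdot z/q),\qquad\|c\|_1\le c_0,
\end{equation}
and similarly for $F'_l$ with coefficients $c'$. The constant $c_0\ge1$ depends only on $f,g$. We take it to bound the $\ell_1$-Lipschitz constants of $F,F'$ as well.

\emph{One trial.} Let $\Gamma$ be the least power of two with $\Gamma\ge16c_0/\veps'$. Draw two independent hash functions from pairwise independent families. The first, $h_1$, maps vertices to $\Gamma\hat m/2^k$ buckets. The second, $h_2$, maps pairs to $\Gamma2^k$ slots. The \emph{tail address} of $p=(u,v)$ is $a(p)=(h_1(u),h_2(p))$. There are $A=\Gamma^2\hat m$ addresses.

Number the pairs by integers $\iota(p)\le n^2$ and put $r_p=(1,\iota(p),\iota(p)^2)$. For an address $a=(a_1,a_2)$ define
\[
Z_a=\sum_{v:\,h_1(v)=a_1}z(v),\qquad R_a=\sum_{p:\,a(p)=a}x_p\,r_p\in\Z_q^3.
\]
Both are linear in $x$. For $1\le j\le\mu$, we have $R_a=jr_p$ exactly when $p$ is the only edge at address $a$ and $x_p=j$. Indeed, all entries are smaller than $q$, so the equality holds in the integers, and it forces $\sum_{a(p')=a}x_{p'}(\iota(p')-\iota(p))^2=0$.

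Define head addresses $a'(p)$ and the quantities $Z'_a,R'_a$ in the same way, with new hash functions and with $v,l$ in place of $u,k$. Draw $\lambda,\lambda'$ with probabilities proportional to $|c_\lambda|,|c'_{\lambda'}|$, and maintain the state
\[
\fii(x)=\frac1{\sqrt{2A}}\sum_a\Big(e(\lambda\cdot Z_a/q)\ket{0,a,R_a}+e(-\lambda'\cdot Z'_a/q)\ket{1,a,R'_a}\Big).
\]
An update applies a phase and a shift of the last register, both controlled by the first two registers. These operations commute. So this is a linear sketch, on $O(\log(\Gamma\mu n))$ qubits including the seeds.

Let
\[
X=\sum_p\sum_{j=1}^\mu\frac j\mu\,\ket{1,a'(p),jr_p}\bra{0,a(p),jr_p},
\]
and let $\zeta$ be the phase of $c_\lambda c'_{\lambda'}$. The vectors $jr_p$ are distinct, so $\zeta X+\bar\zeta X^*$ has norm at most $1$. Measure this observable and multiply the outcome by $\mu A\|c\|_1\|c'\|_1$. The result has modulus at most $2\mu\Gamma^2c_0^2m$. By (\ref{fourier}), its mean given the hash functions is
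\begin{equation}\label{mean}
\sum_p x_p\,\mathbf 1[p\text{ is alone at both of its addresses}]\;F_k(Z_{a(p)})\,F'_l(Z'_{a'(p)}).
\end{equation}

\emph{Error.} Fix an edge $p=(u,v)$. Pairwise independence gives
\[
\Ex\|Z_{a(p)}-z(u)\|_1\le2m\cdot\frac{2^k}{\Gamma\hat m}\le\frac{2^{k+1}}\Gamma,
\]
so $\Ex|F_k(Z_{a(p)})-F_k(z(u))|\le2c_0/\Gamma$. If $F_k(Z_{a(p)})\ne0$, at most $2^{k+1}$ edges have their tail in the bucket of $u$. Given such an $h_1$, the probability that another of them shares the slot of $p$ is at most $2/\Gamma$. The same bounds hold on the head side.

Since $F_k,F'_l$ take values in $[0,1]$ on the quadrant, the expectation of (\ref{mean}) is within $8c_0m/\Gamma\le\veps'm/2$ of $I_{kl}$. By Hoeffding's inequality, the average of $O(\mu^2\Gamma^4c_0^4\veps'^{-2}\log(2\kappa))$ independent trials has the required accuracy and confidence. All these numbers are polynomial in $\mu\log n$.
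\end{proof}

\begin{proposition}\label{prop:dicut}
Let $\alpha'$ be smaller than the ratio of some oblivious rule, for example $\alpha'=0.484$. There is a quantum linear sketch on $(\mu\log n)^{O(1)}$ qubits which, on any stream of insertions and deletions, outputs with probability at least $2/3$ a number between $\alpha'\opt$ and $\opt$.
\end{proposition}

\begin{proof}
Take a rule of ratio $\alpha>\alpha'$ and put $\gamma=(\alpha-\alpha')/24$. Apply Proposition~\ref{prop:edge} to $f_\gamma$ and $1-f_\gamma$ with $\veps=\gamma$, and subtract $\gamma m$ from the estimate. The result lies between $\val_{f_\gamma}-2\gamma m\ge(\alpha-24\gamma)\opt$ and $\val_{f_\gamma}\le\opt$.
\end{proof}

A classical one-pass algorithm needs $\Omega(\sqrt n)$ bits for any ratio above $4/9$, even without deletions \cite{CGV20}. The exponential advantage of \cite{KPV24} therefore persists in the turnstile model.

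\section{Linear sketches for general streaming algorithms}

We now drop all assumptions on the channels.

\begin{theorem}\label{thm}
Let $S,M\ge1$ and $\veps\in(0,1)$, and let $\A$ be an $S$-qubit algorithm. There is a quantum linear sketch on $2S$ qubits with the following property. For every $x\in\Z^d$ with $\|x\|_1\le M$ there is a probability distribution on ordered streams with net vector $x$ and length at most
\begin{equation}\label{length}
L=O(d^3S^2M\veps^{-7})
\end{equation}
such that the output distribution of the sketch on $x$ is within $\veps$ of that of $\A$ on a stream drawn from this distribution. The constant in (\ref{length}) is absolute, and the unitaries of the sketch satisfy $U_i^W=1$ with $W=\lceil8\pi M/\veps\rceil$.
\end{theorem}

We first average $\A$ into a covariant model, and then show that this model has almost all its weight near $D^2$ characters. An invariant mean on $\Z^d$, as in \cite{BP07}, would call for streams of unbounded length. We use the mean over a large finite quotient instead, and split the input into random shares, a device known from the classical theory \cite{HLY19}.

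Put
\begin{equation}
N=\lceil16S/\veps^2\rceil,\qquad B=\lceil2NdW/\veps\rceil,\qquad Q=WJ,
\end{equation}
where $J$ is the least integer for which $Q\ge4(M+2NdB)/\veps$. Then $Q=O(d^2S^2M\veps^{-7})$, and we take $L=3dQ$. Let $G=\Z_Q^d$. For $y\in G$, let $[y]$ be its representative in $\{0,\dots,Q-1\}^d$. Let $\Phi_y$ and $\Phi^-_y$ be the channels by which $\A$ processes the insertion and the deletion of $[y]$, one coordinate after another.

The shares are drawn from the Fej\'er distribution on $\Z_Q$,
\begin{equation}\label{fejer}
\nu_1(y)=\frac1{QJ}\Big|\sum_{j=0}^{J-1}e(jy/Q)\Big|^2.
\end{equation}
For $0<|y|\le Q/2$ we have $\nu_1(y)\le1/(QJ\sin^2(\pi y/Q))\le W/(4y^2)$. So $|y|>B$ has probability at most $W/(2B)$. Let $Y\in G$ have independent coordinates with law $\nu_1$. Put $\mathbf b=(B,\dots,B)$, and let $\nu$ be the law of $\mathbf b+Y$.

Define states of the memory, indexed by $u\in G$, by
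\begin{equation}\label{averaged}
\rho_0(u)=\Phi_u(\rho_{\rm in}),\qquad\rho_{t+1}(u)=\sum_{y\in G}\nu(y)\,\Phi_y\big(\rho_t(u-y)\big).
\end{equation}
Given $t<N$ and purifications $v(u)\in\C^D\otimes\C^D$ of $\rho_t(u)$, put
\begin{equation}
\Psi=|G|^{-1/2}\sum_{u\in G}\ket u\otimes v(u)\in\ell^2(G)\otimes\C^D\otimes\C^D.
\end{equation}
The translations $T_x\ket u=\ket{u-x}$ act on the first factor, and
\[
T_x\Psi=|G|^{-1/2}\sum_u\ket u\otimes v(u+x).
\]
We measure this vector with
\begin{equation}\label{decoder}
\hat E_o=\sum_u\ket u\bra u\otimes(\Phi_u^-)^*(E_o)\otimes1.
\end{equation}
The triple $(\Psi,T,\hat E)$ is a linear sketch, though a very large one. It inherits the behaviour of $\A$.

\begin{lemma}\label{lem:inherit}
If $\|x\|_1\le M$, the distribution of $\hat E$ in $T_x\Psi$ is within $\veps/2$ of the output distribution of $\A$ on a random ordered stream with net vector $x$ and length at most $L$.
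\end{lemma}

\begin{proof}
The outcome $o$ has probability $\Ex_u\tr[E_o\Phi^-_u(\rho_t(u+x))]$. By (\ref{averaged}), this is its probability in the following run of $\A$. Draw $u$ uniformly and $y_1,\dots,y_t$ from $\nu$, all independently, and put $y_0=u+x-y_1-\dots-y_t$ in $G$. Insert $[y_0],\dots,[y_t]$, and then delete $[u]$.

The net vector of this ordered stream equals $x$ on the event
\begin{equation}\label{good}
[u]+x-[y_1]-\dots-[y_t]\in\{0,\dots,Q-1\}^d,
\end{equation}
and its length is then at most $2dQ+M\le L$.

Except with probability $NdW/(2B)\le\veps/4$, all of $[y_1],\dots,[y_t]$ lie in $[0,2B]^d$. Given such shares, (\ref{good}) fails in coordinate $i$ with probability at most $(|x_i|+2NB)/Q$. These probabilities sum to at most $\veps/4$. Conditioning on (\ref{good}) therefore changes the output distribution by at most $\veps/2$.
\end{proof}

To control the spectrum of $\Psi$ we must choose $t$ and the purifications well. We regard a matrix $V$ as a vector in the Hilbert--Schmidt space, where it purifies $VV^*$. In particular $\rho^{(1+i\tau)/2}$ purifies $\rho$ for every real $\tau$.

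The next lemma says that if a channel loses little Holevo information, then these purifications of its inputs are nearly linear functions of those of its outputs. The contraction in the proof goes back to Petz \cite{Pet86}. The interpolation argument is that of the recovery theorem of Junge et al.\ \cite{JRSWW18}, and a related statement for vectors appears in \cite{FHSW22}. We prove the form that we need.

\begin{lemma}\label{lem:purif}
Let $\omega(u)$ be a finite family of states, $\Lambda$ a channel with output space $\C^D$, and $\sigma(u)=\Lambda(\omega(u))$. There are $\tau\in\R$ and a linear map $C$, defined on the $D\times D$ matrices, such that
\begin{equation}\label{purif}
\Ex_u\big\|\omega(u)^{(1+i\tau)/2}-C\big(\sigma(u)^{(1+i\tau)/2}\big)\big\|_2^2\le\chi(\omega)-\chi(\sigma).
\end{equation}
\end{lemma}

\begin{proof}
With $\bar\omega$ and $\bar\sigma=\Lambda(\bar\omega)$ the average states, define
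\[
C_\tau(V)=\Lambda^*\big(V\bar\sigma^{-(1+i\tau)/2}\big)\,\bar\omega^{(1+i\tau)/2}.
\]
Writing $X=V\bar\sigma^{-(1+i\tau)/2}$, the Kadison--Schwarz inequality gives
\[
\|C_\tau(V)\|_2^2=\tr\big[\bar\omega\,\Lambda^*(X)^*\Lambda^*(X)\big]\le\tr[\bar\sigma X^*X]\le\|V\|_2^2.
\]

Fix $u$, write $\omega=\omega(u)$ and $\sigma=\sigma(u)$, and put
\[
h(z)=\tr\big[\omega^{1-z/2}\,\Lambda^*\big(\sigma^{z/2}\bar\sigma^{-z/2}\big)\,\bar\omega^{z/2}\big].
\]
This is a finite sum of exponentials with real exponents, so it is entire and bounded on the strip $0\le\mathrm{Re}\,z\le1$. On the left edge $|h(i\tau)|\le1$, since $\omega^{1-i\tau/2}$ has trace norm $1$ and the other two factors are contractions. On the right edge
\begin{equation}\label{edge}
h(1+i\tau)=\big\langle\omega^{(1+i\tau)/2},\,C_\tau\big(\sigma^{(1+i\tau)/2}\big)\big\rangle,
\end{equation}
which also has modulus at most $1$.

Let $P$ be the support projection of $\sigma$. Then $\Lambda^*(P)\le1$ has expectation $1$ in $\omega$, so it acts as the identity on the support of $\omega$. The supports of $\omega,\sigma$ lie in those of $\bar\omega,\bar\sigma$. Hence $h(0)=1$ and
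\[
2h'(0)=-\tr\,\omega\ln\omega+\tr\,\sigma\ln\sigma-\tr\,\sigma\ln\bar\sigma+\tr\,\omega\ln\bar\omega=-\Delta_u,
\]
where $\Delta_u=H(\omega\|\bar\omega)-H(\sigma\|\bar\sigma)$.

The function $g=1-\mathrm{Re}\,h$ is bounded and harmonic on the strip, and nonnegative on both edges. Dropping the left edge from the Poisson formula gives, for $0<s<1$,
\[
g(s)\ge\int_\R\frac{\sin\pi s}{2(\cosh\pi\tau+\cos\pi s)}\,g(1+i\tau)\,d\tau.
\]
Divide by $s$ and let $s\downarrow0$. By Fatou's lemma,
\[
\frac{\Delta_u}2\ge\int_\R\beta(\tau)\,g(1+i\tau)\,d\tau,\qquad\beta(\tau)=\frac\pi{2(\cosh\pi\tau+1)},
\]
and $\beta$ is a probability density. By (\ref{edge}), the squared norm in (\ref{purif}) with $C=C_\tau$ is at most $2g(1+i\tau)$. Since $\Ex_u\Delta_u=\chi(\omega)-\chi(\sigma)$, the inequality (\ref{purif}) holds on average over $\tau$ with density $\beta$, and so for some $\tau$.
\end{proof}

The characters $\psi_\xi=|G|^{-1/2}\sum_ue(\xi\cdot u/Q)\ket u$, $\xi\in G$, satisfy $T_x\psi_\xi=e(\xi\cdot x/Q)\psi_\xi$. For $s\in G$, cut the $i$-th factor of $G$ into $W$ arcs of $J$ consecutive residues, starting at $s_i$. The products of these arcs are the \emph{cells} of the partition $s$. For a cell $c$, let $P_c$ project onto the span of the $\psi_\xi$ with $\xi\in c$.

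The following lemma plays the role of the absence of weight at infinity in \cite{BP07}.

\begin{lemma}\label{lem:weight}
One can choose $t<N$, the purifications, a partition $s$, and at most $D^2$ of its cells $c_1,\dots,c_r$ so that
\begin{equation}\label{weight}
\sum_{j=1}^r\|P_{c_j}\Psi\|^2\ge1-\eta,\qquad\eta=\frac{\ln D}N.
\end{equation}
\end{lemma}

\begin{proof}
Consider the block diagonal states
\[
\omega_t(u)=\bigoplus_{y\in G}\nu(y)\,\rho_t(u-y).
\]
Their average is $\bigoplus_y\nu(y)\bar\rho_t$. The mean over $u$ is translation invariant, so $\chi(\omega_t)=\chi(\rho_t)$. The channel that reads $y$, applies $\Phi_y$ and forgets $y$ maps $\omega_t(u)$ to $\rho_{t+1}(u)$. Since $\chi(\rho_0)\le\ln D$ and $\chi(\rho_N)\ge0$, there is $t<N$ with
\[
\chi(\omega_t)-\chi(\rho_{t+1})\le\eta.
\]
Fix this $t$, take $\tau$ and $C$ from Lemma~\ref{lem:purif}, and choose $v(u)=\rho_t(u)^{(1+i\tau)/2}$.

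Let $K$ be the reduced state of $\Psi$ on $\ell^2(G)$. The unit vector
\[
\Omega=|G|^{-1/2}\sum_u\ket u\otimes\omega_t(u)^{(1+i\tau)/2}=\bigoplus_y\nu(y)^{(1+i\tau)/2}\,T_{-y}\Psi
\]
has reduced state
\[
\bar K=\sum_y\nu(y)\,T_{-y}KT_{-y}^*.
\]
By (\ref{purif}), $\Omega$ is within distance $\sqrt\eta$ of
\[
\Omega'=|G|^{-1/2}\sum_u\ket u\otimes C\big(\rho_{t+1}(u)^{(1+i\tau)/2}\big).
\]
The range of $C$ has dimension at most $D^2$, so $\Omega'$ has Schmidt rank at most $D^2$. Let $\Pi$ be the projection onto its support in $\ell^2(G)$. Then $\|(1-\Pi)\Omega\|^2\le\eta$, that is,
\begin{equation}\label{rank}
\tr[\Pi\bar K]\ge1-\eta,\qquad\mathrm{rank}\,\Pi\le D^2.
\end{equation}

Next we identify $\bar K$. From (\ref{fejer}), for $\delta\in\Z_Q$,
\[
\sum_y\nu_1(y)\,e(\delta y/Q)=\frac1J\,\#\{(j,j'):\ 0\le j,j'<J,\ j-j'\equiv\delta\}.
\]
This is the probability that two residues differing by $\delta$ lie in the same arc when the starting point is uniform. Put $K_s=\sum_cP_cKP_c$, with the sum over the cells of $s$. Comparing matrix elements in the basis $(\psi_\xi)$ gives
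\[
\bar K=T_{-\mathbf b}\,\big(\Ex_sK_s\big)\,T_{-\mathbf b}^*.
\]

By (\ref{rank}), some $K_s$ has weight at least $1-\eta$ on a subspace of dimension at most $D^2$. By Ky Fan's principle, its $D^2$ largest eigenvalues sum to at least $1-\eta$. As $K_s$ is block diagonal, each of the corresponding eigenvectors can be taken in the range of a single $P_c$. Let $c_1,\dots,c_r$ be the cells that occur. Since $\tr[P_cK_s]=\tr[P_cK]=\|P_c\Psi\|^2$, we obtain (\ref{weight}).
\end{proof}

It remains to replace each of these cells by one character.

\begin{lemma}\label{lem:sketch}
With the choices of Lemma~\ref{lem:weight}, there is a quantum linear sketch on $2S$ qubits, with $U_i^W=1$, whose output distribution is within $\veps/2$ of that of $\hat E$ in $T_x\Psi$ whenever $\|x\|_1\le M$.
\end{lemma}

\begin{proof}
Omit the cells with $P_{c_j}\Psi=0$, and put $P=\sum_jP_{c_j}$ and $\Psi'=P\Psi/\|P\Psi\|$. Each $c_j$ contains exactly one point of the form $Ja_j$ with $a_j\in\Z_W^d$. On $\C^r$, where $r\le2^{2S}$, define
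\[
\fii=\sum_j\frac{\|P_{c_j}\Psi\|}{\|P\Psi\|}\ket j,\qquad U(x)\ket j=e(a_j\cdot x/W)\ket j,\qquad V\ket j=\frac{P_{c_j}\Psi}{\|P_{c_j}\Psi\|}.
\]
Then $V$ is an isometry and $V\fii=\Psi'$. We take $(V^*\hat E_oV)$ as the measurement of the sketch.

By (\ref{weight}) and (\ref{pure}), replacing $T_x\Psi$ by $T_x\Psi'$ changes the outcome distribution by at most $\sqrt\eta\le\veps/4$. For $\xi\in c_j$,
\[
|e(\xi\cdot x/Q)-e(a_j\cdot x/W)|\le2\pi J\|x\|_1/Q\le2\pi M/W\le\veps/4.
\]
The cells are disjoint, so $\|T_x\Psi'-VU(x)\fii\|\le\veps/4$. A second use of (\ref{pure}) finishes the proof.
\end{proof}

Lemmas \ref{lem:inherit} and \ref{lem:sketch} together prove Theorem~\ref{thm}. With Proposition~\ref{prop:merge} it has the following consequence.

\begin{corollary}\label{cor}
Suppose that an $S$-qubit algorithm solves a problem on vectors with $\|x\|_1\le M$, with error probability at most $\delta$ on every ordered stream of length at most $L$. Then the problem is solved with error probability at most $\delta+\veps$
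\begin{itemize}
\item[(i)] by a quantum linear sketch on $2S$ qubits, on streams of any length and order;
\item[(ii)] by an entanglement-assisted simultaneous protocol with $2S$ classical bits per party, when $x$ is split additively among any number of parties.
\end{itemize}
\end{corollary}

The same holds when the algorithm and the sketch may both read a random seed that is not counted as memory. One chooses a single $t$ for which the information loss, averaged over the seed, is at most $\eta$. The streams of Lemma~\ref{lem:inherit} then do not depend on the seed, and the average error is controlled by the concavity of $\sqrt\eta$.

We close the section by comparing with the classical theory. Theorem~\ref{thm} produces a quantum sketch even from a classical algorithm, so it does not reprove \cite{LNW14,JLY26}. Nor could a classical sketch of comparable size be obtained in general, by Proposition~\ref{prop:dicut}. The closest classical statement is that of Hosseini, Lovett and Yaroslavtsev \cite{HLY19}. They convert a one-way protocol for a function of a sum in $\Z_2^d$ into a linear sketch, when the number of parties is of order $d$. In its quantum counterpart, the number of parties does not depend on the group.

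\begin{proposition}
Let $G$ be a finite abelian group and $N=\lceil S/\veps^2\rceil$. Parties $0,\dots,N$ hold $y_0,\dots,y_N\in G$. In turn they apply to an $S$-qubit memory arbitrary channels that depend on their inputs, and the memory is then measured. If this solves a problem about $y_0+\dots+y_N$ with error probability at most $\delta$ for all inputs, then a sketch on $2S$ qubits, given by a unitary representation of $G$, solves it with error probability at most $\delta+\veps$.
\end{proposition}

\begin{proof}
Take $\nu$ uniform on $G$, and use the channel of party $t$ to define $\rho_t$ in (\ref{averaged}). In (\ref{decoder}), give $-u$ to party $t+1$ and $0$ to all later parties. The inputs then always sum to $x$, so $\hat E$ errs in $T_x\Psi$ with probability at most $\delta$. In the proof of Lemma~\ref{lem:weight}, $\bar K$ is now the diagonal part of $K$ in the character basis. Thus (\ref{weight}) holds with single characters as cells. Projecting $\Psi$ onto them costs at most $\sqrt\eta\le\veps$.
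\end{proof}

Theorem~\ref{thm} has three limitations. First, like the theorem of \cite{LNW14}, it asserts the existence of the sketch and gives no efficient way to find or implement it. Second, its streams have polynomially large intermediate entries. It says nothing about algorithms that are correct only when all intermediate entries are $0$ or $1$, a setting in which the classical equivalence fails \cite{KP20}.

Third, we do not know whether the factor $2$ is necessary, although an example shows where it comes from. Let $d=2$, and let the updates apply the shift and clock unitaries $V_1,V_2$ on $\C^D$ or their inverses. These commute only up to a phase, so the algorithm is not a linear sketch, even though its state depends only on $x$. The unitaries $V_i\otimes\bar V_i$, on twice as many qubits, do commute.

\section{Conclusion}

A one-pass quantum algorithm that tolerates deletions on streams of polynomial length may be assumed to prepare a fixed state, multiply its amplitudes by characters of the input, and measure once. Intermediate measurements, resets and knowledge of the order of the updates save at most a factor $2$ in memory. Lower bounds for such algorithms can therefore be proved for the states (\ref{sketch}), or for simultaneous protocols with entanglement.

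This restricted form is still exponentially stronger than classical streaming. It approximates Max-DiCut within $0.484$ using polylogarithmically many qubits, whatever edges are inserted and deleted along the way.

\begin{thebibliography}{99}

\bibitem{LNW14} Y. Li, H. L. Nguyen and D. P. Woodruff, Turnstile streaming algorithms might as well be linear sketches, Proc. STOC (2014).

\bibitem{AHLW16} Y. Ai, W. Hu, Y. Li and D. P. Woodruff, New characterizations in turnstile streams with applications, Proc. CCC (2016).

\bibitem{HLY19} K. Hosseini, S. Lovett and G. Yaroslavtsev, Optimality of linear sketching under modular updates, Proc. CCC (2019).

\bibitem{JLY26} C. Jiang, Y. Liu and H. Yu, Turnstile streaming algorithms might (still) as well be linear sketches, for polynomial-length streams, preprint (2026).

\bibitem{KP20} J. Kallaugher and E. Price, Separations and equivalences between turnstile streaming and linear sketching, Proc. STOC (2020).

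\bibitem{Kal21} J. Kallaugher, A quantum advantage for a natural streaming problem, Proc. FOCS (2021).

\bibitem{KPV24} J. Kallaugher, O. Parekh and N. Voronova, Exponential quantum space advantage for approximating maximum directed cut in the streaming model, Proc. STOC (2024).

\bibitem{WY26} H. Wang and G. Yang, Exponential quantum space advantage for approximating Max-$k$SAT in the streaming setting, arXiv:2606.05366.

\bibitem{KPV25} J. Kallaugher, O. Parekh and N. Voronova, How to design a quantum streaming algorithm without knowing anything about quantum computing, Proc. SOSA (2025).

\bibitem{Vor26} N. Voronova, Four ways to stream: exponential separations from random order and quantum memory, arXiv:2610.06727.

\bibitem{BP07} P. Busch and D. B. Pearson, Universal joint-measurement uncertainty relation for error bars, J. Math. Phys. \textbf{48}, 082103 (2007).

\bibitem{Wer04} R. F. Werner, The uncertainty relation for joint measurement of position and momentum, Quantum Inf. Comput. \textbf{4}, 546 (2004).

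\bibitem{AF98} A. Ambainis and R. Freivalds, 1-way quantum finite automata: strengths, weaknesses and generalizations, Proc. FOCS (1998).

\bibitem{BCWW01} H. Buhrman, R. Cleve, J. Watrous and R. de Wolf, Quantum fingerprinting, Phys. Rev. Lett. \textbf{87}, 167902 (2001).

\bibitem{GKRW06} D. Gavinsky, J. Kempe, O. Regev and R. de Wolf, Bounded-error quantum state identification and exponential separations in communication complexity, Proc. STOC (2006).

\bibitem{FJ15} U. Feige and S. Jozeph, Oblivious algorithms for the maximum directed cut problem, Algorithmica \textbf{71}, 409 (2015).

\bibitem{Sin23} N. G. Singer, Oblivious algorithms for the Max-$k$AND problem, Proc. APPROX (2023).

\bibitem{SSSV23} R. R. Saxena, N. G. Singer, M. Sudan and S. Velusamy, Improved streaming algorithms for maximum directed cut via smoothed snapshots, Proc. FOCS (2023).

\bibitem{BJK04} Z. Bar-Yossef, T. S. Jayram and I. Kerenidis, Exponential separation of quantum and classical one-way communication complexity, Proc. STOC (2004).

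\bibitem{CGV20} C.-N. Chou, A. Golovnev and S. Velusamy, Optimal streaming approximations for all Boolean Max-2CSPs and Max-$k$SAT, Proc. FOCS (2020).

\bibitem{Pet86} D. Petz, Sufficient subalgebras and the relative entropy of states of a von Neumann algebra, Commun. Math. Phys. \textbf{105}, 123 (1986).

\bibitem{JRSWW18} M. Junge, R. Renner, D. Sutter, M. M. Wilde and A. Winter, Universal recovery maps and approximate sufficiency of quantum relative entropy, Ann. Henri Poincar\'e \textbf{19}, 2955 (2018).

\bibitem{FHSW22} T. Faulkner, S. Hollands, B. Swingle and Y. Wang, Approximate recovery and relative entropy I: general von Neumann subalgebras, Commun. Math. Phys. \textbf{389}, 349 (2022).

\end{thebibliography}

\end{document}
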